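\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\lv}{\lambda^{\mathsf{v}}}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Directed connectivity preservers meet lean decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$k$-connectivity preserver} of a digraph $G$ is a subgraph that has the same $i$-edge-connected components as $G$ for every $i \leq k$. A \emph{$k$-fault-tolerant preserver} is a subgraph that has the same strongly connected components as $G$ after the failure of any set of at most $k$ edges. We prove that:
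\begin{itemize}
\item every $n$-vertex digraph has a $k$-connectivity preserver with $\Oh(kn\log n)$ edges, and one can be found in polynomial time;
\item for every $k \geq 2$ and $n \geq 2^{k+4}$, some $n$-vertex digraph needs $\Omega(2^{k/2} n \log n)$ edges in every $k$-fault-tolerant preserver.
\end{itemize}
The first bound is a directed counterpart of the sparse certificates of Nagamochi and Ibaraki, and it is optimal up to the logarithmic factor. It improves the bounds $\Oh(k4^k n\log n)$ and $\Oh(n\sqrt{kn})$ of Hoppenworth, Saranurak, and Wang. The second bound shows that their fault-tolerant preservers have optimal size, $\Theta(n \log n)$, for every fixed $k \geq 2$.

The upper bound uses a refinement along directed cuts that resembles the bounded-order lean refinement of Cygan et al. The parts of the resulting decomposition overlap, and we use leanness to control the overlaps.
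\end{abstract}

\section{Introduction}

Sparse certificates are among the basic tools for connectivity problems. By the theorem of Nagamochi and Ibaraki~\cite{NI92}, every undirected graph on $n$ vertices has a subgraph with at most $k(n-1)$ edges that retains the edge-connectivity of every pair of vertices up to the value $k$. For one-way connectivity in digraphs nothing similar is possible: a complete bipartite graph oriented from one side to the other needs all of its edges already for $k=1$. The natural directed question concerns two-way connectivity.

For vertices $s,t$ of a digraph $G$, let $\lambda_G(s,t)$ be the maximum number of edge-disjoint paths from $s$ to $t$, and let
\[
\kappa_G(s,t) = \min(\lambda_G(s,t),\lambda_G(t,s)).
\]
The relation $\kappa_G(s,t) \geq i$ is an equivalence, and its classes are the \emph{$i$-edge-connected components} of $G$.

\begin{definition}[preservers]
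A spanning subgraph $H$ of a digraph $G$ is a \emph{$k$-connectivity preserver} if $\min(k,\kappa_H(s,t)) = \min(k,\kappa_G(s,t))$ for all $s,t \in V(G)$. It is a \emph{$k$-fault-tolerant preserver} if $H-F$ and $G-F$ have the same strongly connected components for every $F \subseteq E(G)$ with $|F| \leq k$.
\end{definition}
\noindent By Menger's theorem, every $k$-fault-tolerant preserver is a $k$-connectivity preserver.

If $G$ is itself $k$-edge-connected, then a $k$-connectivity preserver needs $kn$ edges, and $2k(n-1)$ edges suffice by Edmonds' branching theorem~\cite{Edmonds73}. More generally, a theorem of Lov\'asz~\cite{Lovasz73} allows one to preserve any single component with $2k(n-1)$ edges. The difficulty is that there may be many components, and the paths that hold one component together may run through the whole digraph. For $k=2$, Georgiadis et al.~\cite{GILP16} obtained connectivity preservers with $\Oh(n)$ edges, and linear size is also achievable for $1$-fault-tolerant preservers~\cite{GIP20}.

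For larger $k$, most of the progress has come from the fault-tolerant side. Chakraborty and Choudhary~\cite{CC20} constructed $k$-fault-tolerant preservers with $\widetilde{\Oh}(k2^k n^{2-1/k})$ edges. In 2025, Hoppenworth, Saranurak, and Wang~\cite{HSW25} reduced this to $\Oh(k4^k n \log n)$. The exponential factor cannot be avoided on this route, because a construction of Baswana, Choudhary, and Roditty~\cite{BCR18} gives a lower bound of $\Omega(2^k n)$. For $k$-connectivity preservers, Hoppenworth et al.\ gave a second construction, with $\Oh(n\sqrt{kn})$ edges.

These are the best bounds known to us, and they leave two questions. Can a $k$-connectivity preserver have size that is at the same time near-linear in $n$ and polynomial in $k$? And can a $k$-fault-tolerant preserver have linear size for fixed $k$, as it can in undirected graphs?

\paragraph*{Our results}
We answer the first question positively and the second negatively. Call an edge of a digraph \emph{$k$-critical} if its deletion changes $\min(k,\kappa(s,t))$ for some vertices $s,t$. Our main result is that such edges are always few. Logarithms are binary throughout.

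\begin{theorem}\label{thm:critical}
For every $k \geq 1$, every $n$-vertex digraph has at most $21kn\log(6n)$ edges that are $k$-critical. If the digraph has no parallel edges and $k \leq n$, then it has at most $22kn\log(6n/k)$ such edges.
\end{theorem}

All edges of a minimal preserver are critical in it, so we obtain the following.

\begin{theorem}\label{thm:preserver}
Given an $n$-vertex digraph $G$ and an integer $k\geq 1$, one can compute in polynomial time a $k$-connectivity preserver of $G$ with $\Oh(kn\log n)$ edges. If $G$ has no parallel edges and $k \leq n$, then the preserver has $\Oh(kn\log(2n/k))$ edges.
\end{theorem}

This removes the factor $4^k$ from the first bound of~\cite{HSW25}. In the second bound, which equals $\Oh(kn\sqrt{n/k})$, it replaces $\sqrt{n/k}$ by $\log(2n/k)$. We do not reach the bound $\Oh(kn)$ of the undirected case. In particular, for constant $k$ our bound has the same order as that of~\cite{HSW25}.

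The result extends to vertex-connectivity. Let $\lv_G(s,t)$ be the maximum number of paths from $s$ to $t$ that pairwise share no edges and no internal vertices.

\begin{theorem}\label{thm:vertex}
Given an $n$-vertex digraph $G$ and an integer $k \geq 1$, one can compute in polynomial time a spanning subgraph with $\Oh(k^3 n\log n)$ edges that preserves $\min(k,\lv(s,t),\lv(t,s))$ for all distinct $s,t \in V(G)$.
\end{theorem}

For fault-tolerant preservers, the logarithm turns out to be necessary as soon as two edges may fail.

\begin{theorem}\label{thm:lower}
For all $k \geq 2$ and $n \geq 2^{k+4}$, there is an $n$-vertex digraph without parallel edges in which every $k$-fault-tolerant preserver has at least $\frac{1}{100}\, 2^{k/2}\, n \log n$ edges.
\end{theorem}

Together with the upper bound of~\cite{HSW25}, this determines the worst-case size of $k$-fault-tolerant preservers as $\Theta(n\log n)$ for every fixed $k \geq 2$.

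\paragraph*{Our techniques}
A tree decomposition is \emph{lean}, in the sense of Thomas~\cite{Thomas90}, if every shortage of disjoint paths between two bags is explained by a small adhesion between them. Bellenbaum and Diestel~\cite{BD02} construct such a decomposition by repeatedly refining along a witness of non-leanness. One step of our proof resembles the idea of Cygan et al.~\cite{CKLPPSW21} to refine only along witnesses that have bounded order and lie in a single bag. Then the adhesions stay small, and the bags, however large, become unbreakable by small cuts. A related notion of bounded-order leanness is due to Carmesin et al.~\cite{CDHH14}; see~\cite{Korhonen25,Kumabe26} for recent algorithmic developments in undirected graphs.

We apply a similar rule to directed edge cuts. A witness is now a pair of vertices $x,y$ of the current bag with $\lambda(x,y)<k$. We take a witness of minimum order and remove from the bag the lighter side of a corresponding minimum cut. At the end we have a star: a central bag that no cut of order less than $k$ can split, surrounded by light sides, each of which has fewer than $k$ edges crossing its boundary in one of the two directions. The cuts that we use form a root-to-leaf path in an ancestor tree of Cheng and Hu~\cite{CH91}.

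In an undirected graph one would now uncross the sides to make them disjoint. The analogous surgery is not available in digraphs, which have no cut trees in general~\cite{Benczur95}. We therefore keep the overlapping sides and argue in three steps.

First, many critical edges are also critical for connectivity from or to a fixed vertex $z$ of the central bag. As in the theorem of Lov\'asz, there are at most $2k$ such edges per vertex. Second, by leanness every side is a minimum cut between $z$ and some vertex. This forces almost every other critical edge to be located, with respect to all sides at once, consistently with the pair of vertices for which it is critical. Third, we make the sides disjoint greedily, starting with the one that contains the most pairs. The boundary that this creates for a later side consists of adhesion edges of earlier sides, and the earlier sides can pay for it. We then recurse, and the depth of the recursion is logarithmic.

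Theorem~\ref{thm:vertex} follows by a random coloring, as in the reduction of Chuzhoy and Khanna~\cite{CK12} from vertex-connectivity to element-connectivity. Theorem~\ref{thm:lower} is proved by a separate, explicit construction. For $k=2$ it consists of the path $0 \to 1 \to \dots \to 2^L-1$ and the edges of the hypercube on the same vertices, each directed towards its smaller end. Similar power-of-two patterns are familiar from the theory of forbidden $0$--$1$ matrices~\cite{Tardos05}.

\section{Preliminaries}\label{s:prelim}

\paragraph*{Cuts}
Digraphs are finite and loopless, and may have parallel edges. Until the end of Section~\ref{s:main} we fix an integer $k \geq 1$ and a digraph $G$ with vertex set $V$, where $|V|=n \geq 1$, and we omit the subscript $G$.

For $Y \subseteq V$, let $\delta^+(Y)$ and $\delta^-(Y)$ be the sets of edges leaving and entering $Y$, and let $d(Y) = |\delta^+(Y)|$. An \emph{$x$--$y$ cut} is a set $Y$ with $x \in Y$ and $y \notin Y$, and its \emph{order} is $d(Y)$. By Menger's theorem, $\lambda(x,y)$ is the minimum order of an $x$--$y$ cut. We put $\lambda(x,x)=\kappa(x,x)=\infty$. The function $d$ is submodular:
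\begin{equation}\label{eq:submod}
d(Y \cap Y') + d(Y \cup Y') \leq d(Y) + d(Y').
\end{equation}
Every $x$--$z$ cut is an $x$--$y$ cut or a $y$--$z$ cut, and therefore
\begin{equation}\label{eq:trans}
\lambda(x,z) \geq \min(\lambda(x,y),\lambda(y,z)) \qquad\text{and}\qquad \kappa(x,z) \geq \min(\kappa(x,y),\kappa(y,z)).
\end{equation}
In particular, $\kappa(x,z) < \kappa(x,y)$ implies $\kappa(y,z) = \kappa(x,z)$.

Reversing all edges of $G$ leaves $\kappa$ unchanged and turns an $x$--$y$ cut $Y$ into the $y$--$x$ cut $V \setminus Y$ of the same order. We refer to this symmetry as \emph{reversal}.

\begin{lemma}\label{lem:ends}
If an edge $e=(u,v)$ leaves a minimum $x$--$y$ cut, then it also leaves a minimum $x$--$v$ cut and a minimum $u$--$y$ cut. Both have order at most $\lambda(x,y)$.
\end{lemma}
\begin{proof}
Let $Y$ be a minimum $x$--$y$ cut that $e$ leaves. It is also an $x$--$v$ cut, so $\lambda(x,v) \leq \lambda(x,y)$. Let $Y'$ be any minimum $x$--$v$ cut. The set $Y \cap Y'$ is an $x$--$y$ cut, so $d(Y\cap Y') \geq d(Y)$, and~\eqref{eq:submod} gives $d(Y \cup Y') \leq d(Y')$. Thus $Y \cup Y'$ is a minimum $x$--$v$ cut, and it contains $u$. The other statement follows by reversal.
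\end{proof}

\paragraph*{Critical edges}
An ordered pair $p=(s,t)$ of distinct vertices is \emph{tight} if $\lambda(s,t) \leq \min(k,\lambda(t,s))$. In that case $\kappa(s,t)=\lambda(s,t)\leq k$. An edge is \emph{critical for} a tight pair $(s,t)$ if it leaves a minimum $s$--$t$ cut. Deleting an edge lowers each value of $\lambda$ by at most one. Hence the deletion of $e$ changes $\min(k,\kappa(s,t))$ if and only if $(s,t)$ or $(t,s)$ is a tight pair for which $e$ is critical.

The following standard argument shows that linearly many pairs suffice.

\begin{lemma}\label{lem:pairs}
There is a set $P_0$ of at most $2n$ tight pairs such that every $k$-critical edge is critical for a pair in $P_0$.
\end{lemma}
\begin{proof}
Let $T$ be a maximum-weight spanning tree of the complete graph on $V$ with weights $r(s,t) = \min(k,\kappa(s,t))$. Let $P_0$ consist of the tight pairs whose vertices are adjacent in $T$. Suppose that $e$ is critical for no pair in $P_0$. Then $\kappa_{G-e}(x,y) \geq r(x,y)$ for every edge $xy$ of $T$. For any distinct $s,t$, all edges on the path between $s$ and $t$ in $T$ have weight at least $r(s,t)$. By~\eqref{eq:trans}, $\kappa_{G-e}(s,t) \geq r(s,t)$, so $e$ is not $k$-critical.
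\end{proof}

For every tight pair $p=(s,t)$ we fix $\lambda(s,t)$ edge-disjoint paths from $s$ to $t$, and we let $F_p$ be the set of their edges. Every edge that is critical for $p$ belongs to $F_p$. Moreover,
\begin{equation}\label{eq:balance}
|F_p \cap \delta^+(Y)| = |F_p \cap \delta^-(Y)| \qquad \text{whenever $Y$ contains both or neither of $s,t$.}
\end{equation}

\paragraph*{Sides}
A \emph{side} is a set $X \subseteq V$ together with a \emph{type}, which is \emph{out} or \emph{in}. The \emph{adhesion} $\sigma(X)$ is $\delta^+(X)$ for an out-side and $\delta^-(X)$ for an in-side, and the \emph{order} of the side is $|\sigma(X)|$. Arbitrarily many edges may cross the boundary of $X$ in the other direction.

The \emph{cut of} a side $X$ is $X$ itself for an out-side and $V\setminus X$ for an in-side. We say that a side \emph{separates} the ordered pair $(x,y)$ if its cut is an $x$--$y$ cut; then its order is at least $\lambda(x,y)$. A side that contains exactly one of $x,y$ separates $(x,y)$ or $(y,x)$, so its order is at least $\kappa(x,y)$.

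\section{Counting critical edges: Proof of Theorem~\ref{thm:critical}}\label{s:main}

\subsection{Refinement step}

We first construct the star. In the next lemma, item~\ref{i:unbreak} says that the central bag is unbreakable, and items~\ref{i:cover} and~\ref{i:lean} express leanness.

\begin{lemma}\label{lem:star}
Let $w$ be a nonnegative weight function on $V$. There are a nonempty set $B \subseteq V$ and a family $\XX$ of sides, each disjoint from $B$, of order less than $k$, and of weight at most $w(V)/2$, such that the following holds for every $z \in B$.
\begin{enumerate}[label=(\alph*)]
\item\label{i:unbreak} $\kappa(x,z) \geq k$ for every $x \in B$.
\item\label{i:cover} Every $x \in V \setminus B$ lies in a side in $\XX$ of order exactly $\kappa(x,z)$.
\item\label{i:lean} Every side in $\XX$ contains a vertex $x$ such that $\kappa(x,z)$ equals the order of the side.
\end{enumerate}
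\end{lemma}
\begin{proof}
Start with $B=V$ and $\XX=\emptyset$. A \emph{witness} is an ordered pair $(x,y)$ of vertices of $B$ with $\lambda(x,y)<k$. While a witness exists, choose one that minimizes $\lambda(x,y)$, and take a minimum $x$--$y$ cut $Y$. The out-side $Y$ and the in-side $V \setminus Y$ both have order $\lambda(x,y)$, and one of them has weight at most $w(V)/2$. Call it $X$, add it to $\XX$, and replace $B$ by $B \setminus X$. Exactly one of $x,y$ leaves $B$. Hence the process terminates with a nonempty set $B$, which satisfies~\ref{i:unbreak}.

Let $z$ belong to the final set $B$. Consider a step that adds a side $X$ of order $\mu$, and any vertex $x$ that is removed from $B$ in this step. Before the step both $x$ and $z$ were in $B$, so $\kappa(x,z) \geq \mu$ by the choice of the witness. Since $X$ contains $x$ and not $z$, we also have $\kappa(x,z) \leq \mu$. Every vertex outside the final set is removed in some step, and every step removes some vertex. This proves~\ref{i:cover} and~\ref{i:lean}.
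\end{proof}

The sides in $\XX$ may cross each other. The next lemma is what remains, in this setting, of the uncrossing arguments of Gomory and Hu~\cite{GH61} and of Bellenbaum and Diestel~\cite{BD02}. Its point is that the conclusion involves the order of $X$, although the separating side is $X'$.

\begin{lemma}\label{lem:uncross}
Let $\XX$ be as in Lemma~\ref{lem:star}, let $X,X' \in \XX$, and let $x,y \in X$. If $X'$ separates $(x,y)$, then $\lambda(x,y)$ is at most the order of $X$.
\end{lemma}
\begin{proof}
Let $\mu$ and $\mu'$ be the orders of $X$ and $X'$. As $\lambda(x,y) \leq \mu'$, we may assume that $\mu' > \mu$. Fix $z \in B$, and use~\ref{i:lean} to choose $x' \in X'$ with $\kappa(x',z) = \mu'$. Since $z \notin X$ and $\mu<\mu'$, we have $x' \notin X$.

Let $Y$ be the cut of $X'$. It is an $x$--$y$ cut of order $\mu'$ that contains exactly one of $x',z$. Both $x'$ and $z$ lie outside $X$, so each of the sets $Y \cup X$ and $Y \setminus X$ also contains exactly one of them. Hence
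\[
d(Y \cup X) \geq \mu' \qquad\text{and}\qquad d(Y \setminus X) \geq \mu'.
\]
If $X$ is an out-side, then~\eqref{eq:submod} applied to $Y$ and $X$ gives $d(Y \cap X) \leq \mu$. If $X$ is an in-side, then~\eqref{eq:submod} applied to $Y$ and $V \setminus X$ gives $d(Y \cup (V \setminus X)) \leq \mu$. Since $x,y \in X$, both $Y \cap X$ and $Y \cup (V \setminus X)$ are $x$--$y$ cuts.
\end{proof}

\subsection{Edges anchored at the central bag}

Let $z \in V$. An edge $(u,v)$ is \emph{anchored at $z$} if it leaves a minimum $z$--$v$ cut of order at most $k$, or a minimum $u$--$z$ cut of order at most $k$. This notion is invariant under reversal.

\begin{lemma}\label{lem:few}
For every $z\in V$ and $U \subseteq V$, at most $2k|U|$ edges with both ends in $U$ are anchored at $z$.
\end{lemma}
\begin{proof}
Let $v \in U$ satisfy $\lambda(z,v) \leq k$, and take $\lambda(z,v)$ edge-disjoint paths from $z$ to $v$. They contain every edge that leaves a minimum $z$--$v$ cut, and each of them has only one edge with head $v$. So at most $k$ edges of the first kind have head $v$. By reversal, at most $k$ edges of the second kind have a given tail.
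\end{proof}

A critical edge that is not anchored is better connected to its pair than the pair is to $z$.

\begin{lemma}\label{lem:anchor}
Let $e=(u,v)$ be critical for a tight pair $(s,t)$, and suppose that $e$ is not anchored at $z$. Then each of $\lambda(s,t)$, $\lambda(t,s)$, $\lambda(s,v)$, and $\lambda(u,t)$ is larger than $\kappa(s,z)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ends}, $e$ leaves a minimum $s$--$v$ cut $Y$, whose order $\rho=\lambda(s,v)$ satisfies $\rho \leq \lambda(s,t) \leq k$. Suppose that $\rho \leq \kappa(s,z)$.

If $z \in Y$, then $Y$ is a $z$--$v$ cut. It is a minimum one, because $\lambda(z,v) \geq \min(\lambda(z,s),\lambda(s,v)) = \rho$. If $z \notin Y$, then $Y$ is an $s$--$z$ cut. It is a minimum one, because $\lambda(s,z) \geq \rho$. By Lemma~\ref{lem:ends}, $e$ then leaves a minimum $u$--$z$ cut of order at most $\rho$. In both cases $e$ is anchored at $z$, a contradiction. Therefore
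\[
\kappa(s,z) < \lambda(s,v) \leq \lambda(s,t) \leq \lambda(t,s).
\]
By reversal we also get $\kappa(t,z) < \lambda(u,t)$. Finally, $\kappa(s,z) < \kappa(s,t)$ implies $\kappa(t,z) = \kappa(s,z)$.
\end{proof}

\subsection{Making the sides disjoint}

For a set $U \subseteq V$ and a set $P$ of tight pairs, let $c(U,P)$ be the number of edges that have both ends in $U$ and are critical for some pair in $P$. The vertices of the pairs need not lie in $U$. Connectivity is always measured in the whole digraph $G$, which does not change during the recursion.

\begin{lemma}\label{lem:step}
Let $U \subseteq V$ and let $P$ be a set of tight pairs. There are an integer $m \geq 0$, pairwise disjoint sets $U_1,\ldots,U_m \subseteq U$, and pairwise disjoint sets $P_1,\ldots,P_m \subseteq P$ such that $|U_i|+|P_i| \leq (|U|+|P|)/2$ for every $i$, and
\[
c(U,P) \leq 2k|U| + 7k|P| + \sum_{i=1}^m c(U_i,P_i).
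\]
\end{lemma}
\begin{proof}
Let $w(x)$ be the number of pairs in $P$ whose first vertex is $x$, plus one if $x \in U$. Thus $w(V) = |U|+|P|$. Apply Lemma~\ref{lem:star} to $w$, obtaining $B$ and $\XX$, and fix $z \in B$.

Call a pair $p=(s,t) \in P$ \emph{outer} if $\kappa(s,z) < \lambda(s,t)$. By Lemma~\ref{lem:anchor}, every edge that is critical for a pair in $P$ that is not outer is anchored at $z$. If $p$ is outer, then $\kappa(s,z)<k$, so $s \notin B$. By Lemma~\ref{lem:star}\ref{i:cover}, we can choose a side $X_p \in \XX$ that contains $s$ and has order $\kappa(s,z)$. This order is smaller than $\kappa(s,t)$, so $X_p$ contains $t$ as well.

An edge is \emph{local for} an outer pair $p$ if it is critical for $p$, is not anchored at $z$, and has both ends in $X_p$.

\begin{claim}\label{cl:local}
For every outer pair $p$, at most $k$ edges that are critical for $p$ are neither anchored at $z$ nor local for $p$.
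\end{claim}
\begin{proof}
Let $p=(s,t)$ and let $(u,v)$ be such an edge. By Lemma~\ref{lem:anchor}, $X_p$ separates neither $(s,v)$ nor $(u,t)$. If $X_p$ is an out-side, then $v \in X_p$, and so the edge enters $X_p$. If $X_p$ is an in-side, then $u \in X_p$, and so the edge leaves $X_p$. In either case,~\eqref{eq:balance} shows that $F_p$ contains at most $|\sigma(X_p)| \leq k$ such edges.
\cqed\end{proof}

Next, we show that local edges behave well with respect to all the sides.

\begin{claim}\label{cl:consistent}
Let $p=(s,t)$ be an outer pair and let $X \in \XX$. Then $X$ contains both or neither of $s,t$. Moreover, for every edge $(u,v)$ that is local for $p$, we have
\begin{align*}
u \in X \ &\Longrightarrow\ s,t \in X \ \Longrightarrow\ v \in X &&\text{if $X$ is an out-side,}\\
v \in X \ &\Longrightarrow\ s,t \in X \ \Longrightarrow\ u \in X &&\text{if $X$ is an in-side.}
\end{align*}
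\end{claim}
\begin{proof}
The vertices $s,t$ lie in $X_p$, and both $\lambda(s,t)$ and $\lambda(t,s)$ exceed the order of $X_p$. By Lemma~\ref{lem:uncross}, $X$ separates neither $(s,t)$ nor $(t,s)$, which is the first statement. The vertices $u,v$ also lie in $X_p$, and by Lemma~\ref{lem:anchor} both $\lambda(u,t)$ and $\lambda(s,v)$ exceed the order of $X_p$. By Lemma~\ref{lem:uncross} again, $X$ separates neither $(u,t)$ nor $(s,v)$. This gives the four implications.
\cqed\end{proof}

We now select sides $X_1,\ldots,X_m \in \XX$ greedily. Say that a side \emph{contains} a pair if it contains both of its vertices. While some outer pair is contained in none of $X_1,\ldots,X_{i-1}$, let $X_i$ be a side in $\XX$ that contains the largest number of such pairs, and let $P_i$ be the set of these pairs. Every outer pair $p$ is contained in $X_p$, so $P_1,\ldots,P_m$ partition the outer pairs. By the greedy choice,
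\begin{equation}\label{eq:greedy}
|P_1| \geq |P_2| \geq \dots \geq |P_m|.
\end{equation}
Put $V_i = X_i \setminus (X_1 \cup \dots \cup X_{i-1})$ and $U_i = U \cap V_i$. The sets $V_i$ are pairwise disjoint, and $|U_i|+|P_i| \leq w(X_i) \leq w(V)/2$, as required. By Claim~\ref{cl:consistent}, both vertices of every pair in $P_i$ lie in $V_i$.

It remains to count the local edges of pairs in $P_i$ that do not lie inside $V_i$. Let $O_i$ be the union of the out-sides among $X_1,\ldots,X_{i-1}$, and let $I_i$ be the union of the in-sides among them. Write $e(A,A')$ for the number of edges with tail in $A$ and head in $A'$. Define
\begin{align*}
N_i &= X_i \setminus O_i, & a_i &= e(O_i,N_i), & b_i &= e(V_i,I_i) &&\text{if $X_i$ is an out-side,}\\
N_i &= X_i \setminus I_i, & a_i &= e(N_i,I_i), & b_i &= e(O_i,V_i) &&\text{if $X_i$ is an in-side.}
\end{align*}

\begin{claim}\label{cl:lost}
For every $p \in P_i$, at most $3k+2a_i+b_i$ edges that are local for $p$ have an end outside $V_i$.
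\end{claim}
\begin{proof}
The two types are exchanged by reversal, so assume that $X_i$ is an out-side. Then $V_i = N_i \setminus I_i$. Let $e=(u,v)$ be local for $p$ and have an end outside $V_i$. The pair $p$ is contained in $X_i$ and in no earlier side, so Claim~\ref{cl:consistent} gives
\[
v \in X_i, \qquad u \notin O_i, \qquad v \notin I_i.
\]
If $u \notin X_i$, then $e$ enters $X_i$. Otherwise $u \in N_i$. If now $v \notin N_i$, then $e$ leaves $N_i$. In the remaining case $v \in N_i \setminus I_i = V_i$, so $u \notin V_i$, and $e$ leaves $N_i \cap I_i$.

We bound the number of edges of $F_p$ of each of these three kinds. Both vertices of $p$ lie in $V_i$, so~\eqref{eq:balance} applies to $X_i$, to $N_i$, and to $N_i \cap I_i$.
\begin{itemize}
\item At most $k$ edges of $G$ leave $X_i$. Hence at most $k$ edges of $F_p$ enter $X_i$.
\item An edge that enters $N_i$ enters $X_i$ or has its tail in $O_i$. So at most $k+a_i$ edges of $F_p$ enter $N_i$, and hence at most $k+a_i$ leave it.
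\item An edge that enters $N_i \cap I_i$ enters $N_i$ or has its tail in $V_i$. So at most $k+a_i+b_i$ edges of $F_p$ enter $N_i \cap I_i$, and hence at most $k+a_i+b_i$ leave it.
\end{itemize}
Every edge that is local for $p$ belongs to $F_p$, so the claim follows by adding the three bounds.
\cqed\end{proof}

An individual value $a_i$ or $b_i$ can be much larger than $k$. On average, however, these values are small.

\begin{claim}\label{cl:charge}
$\sum_{i=1}^m |P_i|\,a_i \leq k|P|$ and $\sum_{i=1}^m |P_i|\,b_i \leq k|P|$.
\end{claim}
\begin{proof}
For $g \in \sigma(X_j)$, let $y(g,j)$ be the end of $g$ outside $X_j$.

Suppose that $g$ is counted in $a_i$. Then there is $j<i$ such that $X_j$ has the same type as $X_i$, $g \in \sigma(X_j)$, and $y(g,j) \in N_i$. Charge $|P_i|$ to $(g,j)$ for one such $j$. The sets $N_i$ that come from sides of the same type are pairwise disjoint, so each $(g,j)$ is charged at most once. By~\eqref{eq:greedy}, its charge is at most $|P_j|$. The first sum is therefore at most $\sum_j |\sigma(X_j)|\,|P_j| \leq k|P|$.

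If $g$ is counted in $b_i$, then there is $j<i$ with $g \in \sigma(X_j)$ and $y(g,j) \in V_i$. The sets $V_i$ are pairwise disjoint, so the same charging bounds the second sum.
\cqed\end{proof}

Consider now the edges counted in $c(U,P)$. By Lemma~\ref{lem:few}, at most $2k|U|$ of them are anchored at $z$. Each of the others is critical for an outer pair, and by Claim~\ref{cl:local} all but at most $k|P|$ of these are local for an outer pair. By Claims~\ref{cl:lost} and~\ref{cl:charge}, the number of edges that, for some $i$, are local for a pair in $P_i$ and have an end outside $V_i$ is at most
\[
\sum_{i=1}^m |P_i|\,(3k+2a_i+b_i) \leq 6k|P|.
\]
Every remaining edge is, for some $i$, critical for a pair in $P_i$ and has both ends in $U \cap V_i = U_i$. It is then counted in $c(U_i,P_i)$.
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{thm:critical}.]
By Lemma~\ref{lem:pairs}, it suffices to bound $c(V,P_0)$. Define the \emph{size} of an instance $(U,P)$ as $|U|+|P|$. Starting from $(V,P_0)$, which has size at most $3n$, apply Lemma~\ref{lem:step} recursively, and discard instances of size zero.

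An instance at depth $j$ has size at most $3n/2^j$, so the recursion has at most $\log(6n)$ levels. The instances on one level have pairwise disjoint vertex sets and pairwise disjoint sets of pairs, so their total size is at most $3n$. Hence the terms $2k|U|+7k|P|$ of one level add up to at most $21kn$. This proves the first bound.

Suppose now that $G$ has no parallel edges and $k \leq n$. Stop the recursion at depth $j=\lceil \log(3n/k) \rceil \leq \log(6n/k)$. Every instance $(U,P)$ at this depth has $|U| \leq k$, and so $c(U,P) \leq |U|^2 \leq k|U|$. These instances contribute at most $kn$ in total. Therefore $c(V,P_0) \leq 21knj + kn \leq 22kn\log(6n/k)$.
\end{proof}

\section{Applications}\label{s:app}

The decomposition of Section~\ref{s:main} is needed only in the analysis. In both applications the algorithm scans the edges once, and deletes an edge whenever the required connectivity values survive its deletion. Each test takes polynomially many maximum flow computations. Connectivity can only decrease when edges are deleted, so no edge of the final subgraph $H$ can be removed.

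\subsection{Edge-connectivity}

\begin{proof}[Proof of Theorem~\ref{thm:preserver}.]
Let $H$ be the $k$-connectivity preserver computed as above. Deleting any edge of $H$ changes $\min(k,\kappa_H(s,t))$ for some $s,t$. Thus every edge of $H$ is $k$-critical in $H$, and Theorem~\ref{thm:critical} applied to $H$ gives both bounds.
\end{proof}

The same argument applies to arbitrary symmetric requirements. If $r(s,t)=r(t,s)$ are integers not exceeding $k$, then every edge-minimal $n$-vertex digraph with $\lambda(s,t) \geq r(s,t)$ for all $s,t$ has $\Oh(kn\log n)$ edges.

\subsection{Vertex-connectivity}

Vertex-connectivity does not satisfy~\eqref{eq:trans}, so the argument of Section~\ref{s:main} cannot be repeated for it. Instead, we guess by a random coloring which vertices need capacities.

\begin{proof}[Proof of Theorem~\ref{thm:vertex}.]
Let $H$ be the subgraph computed as above. For every edge $e$ of $H$ there are distinct vertices $s,t$ and an integer $r \leq k$ such that
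\[
\min(\lv_H(s,t),\lv_H(t,s)) \geq r > \lv_{H-e}(s,t).
\]
By Menger's theorem, there is a set $S$ of fewer than $r$ edges and vertices, not containing $s$ or $t$, that meets every path from $s$ to $t$ in $H-e$. Fix such $s,t,r,S$ for every $e$.

Color each vertex independently white with probability $1/k$, and black otherwise. Obtain $H'$ from $H$ by replacing every black vertex $x$ with two vertices $x^-,x^+$ and an edge $(x^-,x^+)$. The edges that entered $x$ now enter $x^-$, and those that left $x$ now leave $x^+$.

Call an edge $e$ of $H$ \emph{lucky} if its vertices $s,t$ are white and all vertices in its set $S$ are black. This happens with probability at least $k^{-2}(1-1/k)^{k-1} \geq 1/(3k^2)$, where $0^0=1$. Let $e$ be lucky. Paths in $H$ that share no edges and no internal vertices give edge-disjoint paths in $H'$, so $\kappa_{H'}(s,t) \geq r$. The set $S$ gives fewer than $r$ edges that meet every path from $s$ to $t$ in $H'-e$, so $\kappa_{H'-e}(s,t)<r$. Hence $e$ is $k$-critical in $H'$.

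The digraph $H'$ has at most $2n$ vertices. By Theorem~\ref{thm:critical}, at most $42kn\log(12n)$ edges are lucky under any coloring. Taking expectations gives $|E(H)| \leq 126k^3 n\log(12n)$.
\end{proof}

\section{Fault-tolerant preservers: Proof of Theorem~\ref{thm:lower}}\label{s:lower}

Let $L \geq 1$ and $N=2^L$. A \emph{link} is a pair $(a,b)$ of integers with $0 \leq a<b<N$ whose binary expansions differ in exactly one bit. There are $NL/2$ links. We use the following property of links.

\begin{lemma}\label{lem:links}
For every link $(a,b)$ there is an integer $m$ with $a<m\leq b$ such that $(a,b)$ is the only link $(a',b')$ with $a \leq a' < m \leq b' \leq b$.
\end{lemma}
\begin{proof}
Let $b-a=2^j$, and let $m$ be the multiple of $2^j$ with $a<m\leq b$. Consider a link $(a',b')$ as in the statement, and let $b'-a'=2^{j'}$. The numbers $a'$ and $b'$ agree in all bits above bit $j'$, so no multiple of $2^{j'+1}$ lies in $\{a'+1,\ldots,b'\}$. Since $m$ lies in this set, $j' \geq j$. Thus $b'-a' \geq b-a$, which forces $(a',b')=(a,b)$.
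\end{proof}

The links are responsible for the factor $\log n$. For the factor $2^{k/2}$ we attach binary trees, as in the lower bound of~\cite{BCR18}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}.]
Put $h=\lfloor k/2\rfloor-1$, $L=\lfloor \log n\rfloor-h-2$, and $N=2^L$. Then $h \geq 0$ and $2h+2 \leq k$. Since $k \leq \log n-4$, we have $L \geq \frac12\log n$.

For $0 \leq i<N$, the \emph{gadget} at position $i$ consists of two complete binary trees of depth $h$ that share their root $x_i$ and are otherwise disjoint. The \emph{out-tree} is directed away from $x_i$, and the \emph{in-tree} is directed towards $x_i$. If $h=0$, then $x_i$ is the only leaf of both trees. The digraph $G$ consists of the $N$ gadgets and the following edges:
\begin{itemize}
\item the \emph{spine edges} $(x_i,x_{i+1})$ for $0 \leq i<N-1$;
\item for every link $(a,b)$, a \emph{link edge} from every leaf of the out-tree at $b$ to every leaf of the in-tree at $a$.
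\end{itemize}
A gadget has fewer than $2^{h+2}$ vertices, so $G$ has at most $n$ vertices. We add isolated vertices to reach exactly $n$.

\begin{claim}\label{cl:needed}
Every $k$-fault-tolerant preserver of $G$ contains every link edge.
\end{claim}
\begin{proof}
Let $e=(u,v)$ be a link edge for a link $(a,b)$, and let $m$ be given by Lemma~\ref{lem:links}. Let $Q_u$ be the path from $x_b$ to $u$ in the out-tree at $b$, and let $Q_v$ be the path from $v$ to $x_a$ in the in-tree at $a$.

Define a set $Y$ as follows. Take all vertices of the gadgets at positions $i<a$ and at positions $m \leq i \leq b$. Remove the vertices of the out-tree at $b$ that are not on $Q_u$. Add the vertices of the in-tree at $a$ that are not on $Q_v$. Then $u \in Y$ and $v \notin Y$.

The only spine edges that leave $Y$ are $(x_{a-1},x_a)$ and $(x_b,x_{b+1})$, if they exist. The only tree edges that leave $Y$ are the $h$ edges branching off $Q_u$ in the out-tree at $b$ and the $h$ edges merging into $Q_v$ in the in-tree at $a$. Now suppose that a link edge for a link $(a',b')$ leaves $Y$. Its tail is in $Y$, so $b'<a$ or $m \leq b' \leq b$. Its head is not in $Y$, so $a \leq a'<m$ or $a'>b$. Since $a'<b'$, this means that $a \leq a'<m\leq b'\leq b$, and hence $(a',b')=(a,b)$. The only leaf of the out-tree at $b$ inside $Y$ is $u$, and the only leaf of the in-tree at $a$ outside $Y$ is $v$. So the edge is $e$.

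Thus the set $F=\delta^+(Y)\setminus\{e\}$ has at most $2h+2 \leq k$ edges. The path $Q_v$, the spine from $x_a$ to $x_b$, the path $Q_u$, and the edge $e$ form a cycle that avoids $F$. Hence $u$ and $v$ are strongly connected in $G-F$. On the other hand, no edge leaves $Y$ in $G-F-e$, so $v$ is not reachable from $u$ in any subgraph of $G-F-e$.
\cqed\end{proof}

We have $N > n/2^{h+3}$ and $h \geq (k-3)/2$. The number of link edges is therefore
\[
\frac{NL}{2}\cdot 4^h \;\geq\; \frac{2^h nL}{16} \;\geq\; \frac{2^h n\log n}{32} \;\geq\; \frac{2^{k/2}\, n\log n}{100}. \qedhere
\]
\end{proof}

\section{Conclusions}

We have shown that all two-way edge-connectivities of a digraph, up to $k$, can be preserved with $\Oh(kn\log n)$ edges, and that preserving strong connectivity under two edge failures already requires $\Omega(n\log n)$ edges. Several questions remain.

First, can the logarithm in Theorem~\ref{thm:critical} be removed? It comes only from the depth of our recursion. The construction of Section~\ref{s:lower} shows that a linear bound cannot be obtained through $k$-fault-tolerant preservers.

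Second, the exact dependence on $k$ for fault-tolerant preservers is not known. For $k \geq 2$ and large $n$, the worst-case size lies between $\Omega(2^k n+2^{k/2}n\log n)$ and $\Oh(k4^k n\log n)$.

Third, our algorithms are polynomial but far from linear. It would be interesting to compute a $k$-connectivity preserver of near-optimal size in near-linear time for every fixed $k$.

\end{document}
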